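\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\F{\mathbb F_2}
\def\K{\mathcal K}
\def\T{\mathcal T}
\def\sign{\operatorname{sign}}
\def\curl{\operatorname{curl}}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{defn}[dfn]{Definition}
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}

\title[Growth of the intersection pairing]{Growth of the intersection pairing on negatively curved 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

1.1. How large can the algebraic intersection number of two cycles be, compared with their sizes? The pairing is bilinear, so the most one can hope for is a bound by the product of the sizes. For curves on hyperbolic surfaces, measured by length, no such universal bound exists: a geodesic of small length $l$ can be crossed once by a geodesic whose length is of order $|\log l|$. The difficulty lies in the thin part. We shall see that for 2-cycles in hyperbolic 4-manifolds the product bound does hold, whatever the thin part looks like.

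\medskip
1.2. For an oriented 4-manifold $M$ let $\langle\cdot,\cdot\rangle$ be the intersection pairing on $H_2(M,\R)$.

\begin{defn}
The {\em simplicial norm} $\|a\|$ of $a\in H_2(M,\R)$ is the infimum of $\sum|c_i|$ over singular cycles $\sum c_i\sigma_i$ representing $a$. A map of a closed connected surface to $M$ is {\em incompressible} if it is injective on $\pi_1$.
\end{defn}

Let $\sigma_j:\Sigma_j\to M$ ($j=1,2$) be maps of closed oriented connected surfaces to a complete oriented hyperbolic 4-manifold. M.~Kapovich \cite[Theorem 1.2]{Ka} proved that if both maps are incompressible, then $|\langle[\sigma_1],[\sigma_2]\rangle|$ is bounded by a function of the two Euler characteristics. The explicit bound given there, under an additional maximality hypothesis, is exponential in the genus. He conjectured that incompressibility is unnecessary \cite[Conjecture 1.13]{Ka}. Our main theorem proves this conjecture and gives the optimal order of growth.

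\begin{thm}\label{t1}
There is a universal constant $C_1$ such that for every complete oriented hyperbolic 4-manifold $M$ and all $a,b\in H_2(M,\R)$,
$$
|\langle a,b\rangle|\le C_1\,\|a\|\,\|b\|.
$$
In particular, for arbitrary maps $\sigma_j:\Sigma_j\to M$ of closed oriented connected surfaces,
$$
|\langle[\sigma_1],[\sigma_2]\rangle|\le 4C_1\,|\chi(\Sigma_1)|\,|\chi(\Sigma_2)|.
$$
\end{thm}

The second inequality follows from the first because $\|[\sigma_j]\|\le2|\chi(\Sigma_j)|$, see \cite{Gr}. No finiteness assumption is made on $M$ or $\pi_1(M)$.

\medskip
1.3. Let $M(e,g)$ be the total space of the oriented $\R^2$-bundle with Euler number $e$ over the closed oriented surface of genus $g\ge2$. Gromov, Lawson and Thurston \cite{GLT} conjectured that $|e|\le 2g-2$ whenever $M(e,g)$ carries a complete hyperbolic metric. Theorem \ref{t1} bounds $|e|$ quadratically in $g$. Using the fact that the zero section is embedded, we obtain a linear bound, which is also valid in variable curvature.

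\begin{thm}\label{t2}
There is a universal constant $C_2$ with the following property. Let $M$ be a complete oriented Riemannian 4-manifold with sectional curvature $-\kappa^2\le K_M\le-1$. Let $\Sigma\subset M$ be a closed oriented connected incompressible surface of genus $g\ge2$, embedded smoothly or locally flatly. Then
$$
|\langle[\Sigma],[\Sigma]\rangle|\le C_2\,\kappa^2\,(g-1).
$$
\end{thm}

\begin{cor}\label{c1}
If a complete hyperbolic manifold is homeomorphic to $M(e,g)$, then $|e|\le C_2(g-1)$.
\end{cor}

Thus the inequality of Gromov, Lawson and Thurston holds up to a universal factor. We do not compute $C_1$ and $C_2$, and the conjectured value $2$ of the constant in Corollary \ref{c1} is not proved here.

M.~Anderson \cite{An} showed that every $M(e,g)$ has a complete metric of pinched negative curvature. Theorem \ref{t2} and a calculation in the Appendix determine, up to a constant, how much pinching is needed.

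\begin{cor}\label{c2}
Let $p(e,g)$ be the infimum of the numbers $\kappa^2$ such that $M(e,g)$ has a complete metric with $-\kappa^2\le K\le-1$. Then
$$
\frac1{1+C_2}\Big(1+\frac{|e|}{g-1}\Big)\le p(e,g)\le4\Big(1+\frac{|e|}{g-1}\Big).
$$
\end{cor}

\medskip
1.4. Hyperbolic structures on bundles $M(e,g)$ with $e\ne0$ were first constructed in \cite{GLT,Ku,Ka1}; the examples of Anan'in and Chiovetto \cite{AC} reach $|e|=\frac35(2g-2)$. Fix one such manifold, and let $\sigma_1,\sigma_2$ be connected coverings of its zero section of degrees $k,l$. Then
$$
\langle[\sigma_1],[\sigma_2]\rangle=kle=\frac{e}{(2g-2)^2}\,\chi(\Sigma_1)\chi(\Sigma_2).
$$
So the order of growth in Theorem \ref{t1} cannot be lowered, even for incompressible maps. The finite coverings of the same manifold show that the order in Corollary \ref{c1} is optimal. By Corollary \ref{c2}, so is the factor $\kappa^2$ in Theorem \ref{t2}.

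\medskip
1.5. Kapovich also conjectured that in a 4-manifold of pinched negative curvature the intersection number of two surfaces is bounded in terms of their genera and the pinching \cite[Conjecture 1.11]{Ka}. This is false, so the hypothesis of constant curvature in Theorem \ref{t1} cannot be relaxed to pinching.

\begin{thm}\label{t3}
For every $\kappa>1$ and every integer $n\ge1$ there is a complete oriented 4-manifold $M$ with $-\kappa^2\le K_M\le-1$ which contains two embedded incompressible surfaces $Q_1,Q_2$ of genus $2$ with $|\langle[Q_1],[Q_2]\rangle|=n$.
\end{thm}

\medskip
1.6. Several other upper bounds were known. A.~Reznikov \cite{Re} bounded the intersection number of arbitrary singular surfaces in a {\em closed} negatively curved 4-manifold $M$, in terms of their genera, the pinching and $\chi(M)$. I.~Belegradek \cite{Be1,Be2} proved finiteness theorems for intersection pairings of pinched negatively curved manifolds with a fixed fundamental group which does not split over a virtually nilpotent subgroup; this hypothesis excludes surface groups. S.~L.~Ho \cite{Ho} bounded the Euler number of a conformally flat circle bundle with a fundamental polyhedron of a special type by a quadratic function of the number of faces. Finally, \cite{Ka} also bounds the {\em geometric} intersection number of incompressible surfaces, which we do not consider.

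\medskip
1.7. The proof of Theorem \ref{t1} starts, as in \cite{Ka}, from geodesic triangles and the thick-thin decomposition. However, we use only the areas of the triangles, and never try to control their position in the thin part. By Stokes' theorem, the contribution of a Margulis tube or cusp is a linking number in its boundary. This boundary is a quotient of $\R^3$ or $\R^3\setminus\{0\}$ by a group $H$ of similarities, so linking is computed by the Gauss kernel summed over $H$. Termwise estimates of the sum lose a logarithm. The loss disappears when the terms of $h$ and $h^{-1}$ are added first. This is done in Section 2, and the theorem is deduced in Section 3.

Theorem \ref{t2} is proved in Section 4. After passing to a finite covering, we find a possibly nonorientable surface $S$ which is homologous to $\Sigma$ modulo 2, has normal Euler number zero, and has Betti numbers $O(\kappa^2g)$. Then we compare the double coverings branched along $S$ and $\Sigma$. This use of branched coverings goes back to Massey \cite{Ma}, Rokhlin \cite{Ro} and Hsiang--Szczarba \cite{HS}; see also \cite{LRS}. The principle that signature defects grow at most linearly with the complexity of a 3-manifold is due to Cheeger--Gromov \cite{CG} and Cha \cite{Ch}, and a related argument for knots appears in \cite{DJLT}. The possibility of bounding $e$ by means of $\eta$-invariants is mentioned in \cite[\S1.6]{Ka}.

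Theorem \ref{t3} is proved in Section 5. Throughout, $C$ and $c$ denote positive universal constants which may change from line to line.

\section{Linking on the boundaries of Margulis cones}

2.1. {\bf Notations.} We use the model $\H^4=\{(x,t):x\in\R^3,\ t>0\}$; for standard facts on elementary groups see \cite{Bo1}. Let $H$ be a nontrivial discrete torsion-free group of orientation preserving isometries fixing $\infty$. Each $h\in H$ acts by $(x,t)\mapsto(hx,\lambda_ht)$, where $x\mapsto hx$ is a similarity with ratio $\lambda_h$ and linear part $O_h$. There are two cases.

{\em Parabolic case.} All $\lambda_h$ equal $1$. We set $\Omega=\R^3$.

{\em Loxodromic case.} The group $H$ is cyclic, and we may assume that it fixes $0$. We set $\Omega=\R^3\setminus\{0\}$. In this case we always assume that the generator has translation length at most $1$.

In both cases $H$ acts freely and properly discontinuously on $\Omega$. Put
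$$
r(x)=\inf_{h\ne1}|hx-x|.
$$
This function is positive on $\Omega$ and satisfies $r(hx)=\lambda_hr(x)$. Since $|h^{-1}x-x|=\lambda_h^{-1}|hx-x|$, the infimum may be taken over the elements with $\lambda_h\le1$. Hence $r$ is 2-Lipschitz. In the loxodromic case $r(x)\le|x|$.

We give $Y=\Omega/H$ the metric $|dx|/r(x)$, and write $\|\cdot\|_1$, $\|\cdot\|_\infty$ for the $L^1$ and $L^\infty$ norms of forms on $Y$. The aim of this section is the following estimate, in which $C$ does not depend on $H$.

\begin{prop}\label{link}
For all smooth compactly supported 1-forms $\phi,\psi$ on $Y$,
$$
\Big|\int_Y\phi\wedge d\psi\Big|\le C\,\|d\phi\|_1\,\big(\|d\psi\|_1+\|d\psi\|_\infty\big).
$$
\end{prop}

It suffices to find a continuous 1-form $\psi'$ on $Y$, with arbitrary support, such that
\begin{equation}\label{prim}
d\psi'=d\psi\ \text{ weakly},\qquad\|\psi'\|_\infty\le C\big(\|d\psi\|_1+\|d\psi\|_\infty\big).
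\end{equation}
Indeed, then $\int\phi\wedge d\psi=\int d\phi\wedge\psi'$. Let $B=\curl\psi$ be the Euclidean vector field on $\Omega$ corresponding to the lift of $d\psi$. We look for $\psi'$ in the form $V\cdot dx$ with $\curl V=B$.

\medskip
2.2. {\bf Proof of (\ref{prim}) for noncyclic $H$.} By the Bieberbach theorems and the classification of flat manifolds of dimensions 2 and 3, $H$ has a normal subgroup $\Lambda$ of index at most $6$ which consists of translations and has rank 2 or 3. Rescale so that the shortest nonzero vector of $\Lambda$ has length $10$. Then $10/6\le r\le10$, so we may use the Euclidean metric. We may also work on $\R^3/\Lambda$ and average $\psi'$ over $H/\Lambda$ at the end.

Suppose first that $\Lambda$ has rank 3. Let $\Delta=-\sum\partial_i^2$, and let $E$ be the Green function of the torus: $E$ is even and $\Delta E=\delta_0-1/\mathrm{vol}$. We claim that
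\begin{equation}\label{green}
|\nabla E(z)|\le C\big(1+d(z,0)^{-2}\big).
\end{equation}
Let $E_0$ be the product of $1/(4\pi|z|)$ with a fixed radial cut-off function supported in the unit ball. Then $\Delta E_0=\delta_0+f$, where $f$ is a fixed smooth function supported in that ball. The function $v=\partial_i(E-E_0)$ is smooth and odd, and $\Delta v=-\partial_if$. Therefore $\int|\nabla v|^2=\int f\,\partial_iv$, which gives $\|\nabla v\|_{L^2}\le\|f\|_{L^2}$. Being odd, $v$ has mean zero on the ball of radius 2 about $0$. The Poincar\'e inequality and the interior elliptic estimate now give $|v|\le C$ on the unit ball. Outside this ball $v$ is harmonic, so $|v|\le C$ everywhere by the maximum principle. This proves (\ref{green}).

The field $B$ has zero divergence and zero mean. Hence $V=\curl(E*B)$ satisfies $\curl V=B$, and (\ref{green}) gives the bound in (\ref{prim}).

If $\Lambda$ has rank 2, add to it a long vector orthogonal to its span. Since $\psi$ has compact support, it defines a form on the resulting torus, and we obtain $V$ as above. As the added vector tends to infinity, these fields are uniformly bounded and satisfy $\Delta V=\curl B$. So a subsequence converges locally uniformly to the required field on $\R^3/\Lambda$. \qed

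\medskip
2.3. From now on $H$ is cyclic. For $z\in\R^3\setminus\{0\}$ let $k(z)$ be the linear map $w\mapsto(w\times z)/|z|^3$. Up to the factor $4\pi$ this is the kernel of the Gauss linking integral and of the Biot--Savart law (see \cite[Chapter III]{AK}). For every orientation preserving linear similarity $O$,
\begin{equation}\label{kid}
k(z)^{T}=k(-z)=-k(z),\qquad O^{T}k(Oz)\,O=k(z).
\end{equation}
For $x,y\in\Omega$ put
$$
G_h(x,y)=k(x-hy)\,O_h,\qquad\text{so that}\quad\|G_h(x,y)\|=\frac{\lambda_h}{|x-hy|^2}.
$$
Call the pair $(x,y)$ {\em reduced} if $0<|x-y|^2\le\lambda_h^{-1}|x-hy|^2$ for all $h\in H$. By (\ref{kid}) we have $G_h(x,y)^T=G_{h^{-1}}(y,x)$. In particular, $(y,x)$ is reduced whenever $(x,y)$ is.

\begin{lem}\label{sum}
If $(x,y)$ is reduced, then
$$
\Big\|\sum_{h\ne1}G_h(x,y)\Big\|\le\frac{C}{r(x)\,r(y)}.
$$
\end{lem}

\proof By the symmetry just noted, it is enough to bound the sum by $C/r^2$, where $r=r(y)$. In the loxodromic case this inequality is invariant under dilations, so we assume $|y|=1$.

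Step 1. There is a line $L\subset\R^3$ such that each $h\in H$ is a rotation about $L$ through an angle $\theta_h\in(-\pi,\pi]$, followed by a translation along $L$ by $\ell_h\in\R$ (parabolic case) or by the dilation with ratio $e^{\ell_h}$ (loxodromic case). Let $R$ be the distance from $y$ to $L$. In the loxodromic case $R\le1$ and $r\le1$. The map $h\mapsto(\ell_h,R\theta_h)$ embeds $H$ as a subgroup of the flat cylinder $\R\times(\R/2\pi R\Z)$, which we interpret as a line if $R=0$. Let
$$
|h|=(\ell_h^2+R^2\theta_h^2)^{1/2}
$$
be the distance to the origin in this cylinder.

Call $h$ {\em moderate} if $|\log\lambda_h|\le3$; in the parabolic case all elements are moderate. In the two cases $|hy-y|^2$ equals, respectively,
$$
\ell_h^2+4R^2\sin^2(\theta_h/2),\qquad(\lambda_h-1)^2+4\lambda_hR^2\sin^2(\theta_h/2).
$$
Thus for moderate $h$ we have
\begin{equation}\label{mod}
c|h|\le|hy-y|\le C|h|,\qquad\|O_h-I\|\le C\min\{1,|h|/R\},
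\end{equation}
where the minimum is $1$ if $R=0$. It follows that $|h|\ge cr$ for all $h\ne1$; if $h$ is not moderate, this holds because $r\le1$. So $H$ is a $cr$-separated subset of the cylinder. The number $n(D)$ of elements $h\ne1$ with $|h|\le D$ therefore vanishes for $D<cr$, and for all $D>0$
\begin{equation}\label{count}
n(D)\le C\,\frac Dr\Big(1+\frac{\min\{D,R\}}r\Big),\qquad n(D)\le C\,\frac{D^2}{r^2}.
\end{equation}
For fixed $y$ the first bound is linear in $D$. Hence the series in the lemma converges absolutely in the parabolic case. In the loxodromic case absolute convergence follows from the next step.

Step 2. Consider the elements which are not moderate; here $H$ is loxodromic. For every $h$ we have
$$
\Big|\frac{|x-hy|^2}{2\lambda_h|x|}-\cosh(\ell_h-\log|x|)\Big|\le1.
$$
Some $h$ satisfies $|\ell_h-\log|x||\le1$. Since $(x,y)$ is reduced, we get $\cosh\log|x|\le\cosh1+2$, and so $|\log|x||\le2$. Consequently $\|G_h\|\le Ce^{-|\ell_h|}$ when $|\ell_h|>3$. Every unit interval contains $\ell_h$ for at most $C/r^2$ elements $h$. Thus the elements which are not moderate contribute at most $C/r^2$.

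Step 3. Put $z=x-y$. By (\ref{mod}) there is a universal $C_0\ge1$ such that $|hy-y|\ge2|z|$ for all moderate $h$ with $|h|>C_0|z|$. As the pair is reduced, $\|G_h\|\le|z|^{-2}$ for every $h$. So the moderate elements with $0<|h|\le C_0|z|$ contribute at most $n(C_0|z|)\,|z|^{-2}\le C/r^2$.

Step 4. The remaining elements form a set invariant under $h\mapsto h^{-1}$. Take such an $h$, and put $u=hy-y$ and $O=O_h$. Then $h^{-1}y-y=-O^{-1}u$, so
$$
G_h+G_{h^{-1}}=k(z-u)\,O+k(z+O^{-1}u)\,O^{-1}.
$$
The derivative of $k$ is homogeneous of degree $-3$. Hence replacing $z$ by $0$ on the right makes an error of norm at most $C|z|/|h|^3$. By (\ref{kid}), what is left is $O^Tk(u)-k(u)\,O$, whose norm is at most $2\|O-I\|/|u|^2$. By (\ref{mod}),
$$
\|G_h+G_{h^{-1}}\|\le C\Big(\frac{|z|}{|h|^3}+\frac{\min\{1,|h|/R\}}{|h|^2}\Big).
$$
We sum over the shells $D/2<|h|\le D$, where $D$ runs through the integer powers of $2$. By (\ref{count}),
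$$
\sum_{D\ge|z|}n(D)\frac{|z|}{D^3}\le\frac C{r^2},
$$
$$
\sum_{D\ge cr}n(D)\frac{\min\{1,D/R\}}{D^2}\le C\sum_{D\ge cr}\Big(\frac1{rD}+\frac1{r^2}\min\Big\{\frac DR,\frac RD\Big\}\Big)\le\frac C{r^2}.
$$
This proves the lemma. \qed

\medskip
2.4. {\bf Proof of (\ref{prim}) for cyclic $H$.} Invariance of the lift of $d\psi$ means that $\lambda_h^3B(hy)=O_hB(y)$. The pointwise norm of $d\psi$ is $r^2|B|$. Hence, for any measurable fundamental set $\Phi\subset\Omega$,
$$
\|d\psi\|_1=\int_\Phi\frac{|B(y)|}{r(y)}\,dy.
$$
For $x\in\Omega$ define
$$
V(x)=\frac1{4\pi}\int_\Omega k(x-y)B(y)\,dy.
$$
Using a partition of unity, write the lift of $\psi$ as the sum of the $H$-translates of one compactly supported form. This gives $B=\sum_hB_h$, where each $B_h$ is compactly supported and divergence-free. In the parabolic case $\sum|B_h|$ is bounded and is supported within a bounded distance of $L$. In the loxodromic case it is bounded by a multiple of $|y|^{-2}$. In both cases the integral converges absolutely, and $V$ is the locally uniform sum of the Biot--Savart potentials of the fields $B_h$. So $V$ is continuous and $\curl V=B$ weakly on $\Omega$. By (\ref{kid}) the form $\psi'=V\cdot dx$ is $H$-invariant. Its pointwise norm is $r|V|$.

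Fix $x$. Every orbit $Hy$ other than $Hx$ contains a point forming a reduced pair with $x$: take $hy$, where $h$ minimizes $\lambda_h^{-1}|x-hy|^2$. So, ignoring a null set, we may choose $\Phi$ to consist of such points. Then
$$
4\pi V(x)=\int_\Phi\sum_{h\in H}G_h(x,y)B(y)\,dy.
$$
By Lemma \ref{sum}, the terms with $h\ne1$ contribute at most $C\|d\psi\|_1/r(x)$. It remains to consider $h=1$.

If $|x-y|\ge r(x)/10$, then $r(y)\le12|x-y|$, and so $\|G_1(x,y)\|\le120/(r(x)r(y))$. These points contribute at most $C\|d\psi\|_1/r(x)$ as well. If $|x-y|<r(x)/10$, then $r(y)\ge r(x)/2$. These points contribute at most
$$
\frac{4\|d\psi\|_\infty}{r(x)^2}\int_{|x-y|<r(x)/10}\frac{dy}{|x-y|^2}\le\frac{C\|d\psi\|_\infty}{r(x)}.
$$
This proves (\ref{prim}), and with it Proposition \ref{link}. \qed

\section{Proof of Theorem \ref{t1}}

3.1. {\bf Notations.} Write $M=\H^4/\Gamma$, and let $\mu$ be a Margulis constant for $\H^4$. Every nontrivial element of $\Gamma$ lies in a unique maximal elementary subgroup, and such a subgroup is its own normalizer. Let $\varepsilon>0$ be a small universal constant, to be fixed in Lemma \ref{cones}, and put $\delta=\varepsilon/10$. Let $\mathcal H$ be the set of maximal elementary subgroups which are parabolic or are generated by a loxodromic element of translation length at most $\varepsilon$. Open hyperbolic balls are denoted by $B(p,\delta)$.

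\medskip
3.2. Step 1. We replace the Margulis cones by regions with smooth boundary. Given $H\in\mathcal H$, choose coordinates as in 2.1. Smoothing the function $3r/(2\varepsilon)$ by means of an $H$-invariant partition of unity, we obtain a smooth function $u$ on $\Omega$ with
$$
r\le\varepsilon u\le2r,\qquad|\nabla u|\le4/\varepsilon,\qquad u(hx)=\lambda_hu(x).
$$
In the loxodromic case put $u(0)=0$. Define
$$
\K_H=\{(x,t)\in\H^4:t\ge u(x)\},\qquad\T_H=\K_H/H.
$$
We make this choice for one group in each conjugacy class and transport it by $\Gamma$.

\begin{lem}\label{cones}
If $\varepsilon$ is small enough, then:

(i) every ball $B(p,\delta)\subset\H^4$ meets at most one of the sets $\K_H$;

(ii) if $p$ is not interior to any $\K_H$, then $B(p,\delta)$ projects injectively to $M$;

(iii) the vertical projection $\partial\T_H\to Y=\Omega/H$ is $C$-bilipschitz, and $\partial\K_H\cap B(p,\delta)$ has 3-dimensional volume at most $C$ for every $p$.
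\end{lem}

\proof (i) We check that every $(x,t)\in\K_H$ is moved at most $C\sqrt\varepsilon$ by a nontrivial element of $H$, where $C$ is independent of $\varepsilon$. Since $r(x)\le\varepsilon t$, there is $h\ne1$ with $\lambda_h\le1$ and $|hx-x|\le2\varepsilon t$. If $\lambda_h\ge1-\sqrt\varepsilon$, this $h$ will do. Otherwise $H$ is loxodromic and $\sqrt\varepsilon\,|x|\le|hx-x|\le2\varepsilon t$. Then $(x,t)$ is within $2\sqrt\varepsilon$ of the axis, and the generator will do. Now fix $\varepsilon$ with $C\sqrt\varepsilon+2\delta<\mu$. If $B(p,\delta)$ meets $\K_H$ and $\K_{H'}$, the Margulis lemma at $p$ gives $H=H'$.

(ii) Suppose that $\gamma\ne1$ moves $p$ at most $2\delta$. Then $\gamma$ lies in some $H\in\mathcal H$. In the corresponding coordinates $p=(x,t)$ satisfies $r(x)\le|\gamma x-x|\le t\sinh2\delta<\varepsilon t/2$. Thus $t>u(x)$.

(iii) The hypersurface $\partial\K_H$ is the graph of $u$ over $\Omega$, with the metric $(|dx|^2+du^2)/u^2$. Both assertions follow from the bounds on $u$ and $\nabla u$. \qed

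\medskip
So the sets $\T_H$, one for each conjugacy class, form a locally finite family of disjoint closed submanifolds of $M$. Let $M_0$ be the complement of their interiors.

\medskip
3.3. Step 2. Represent $a$ by a cycle $z=\sum c_i\sigma_i$. Straightening does not increase $\sum|c_i|$, so we assume that the $\sigma_i$ are geodesic triangles. Let $m$ be the sum of their area measures, pushed forward to $M$ and weighted by $|c_i|$. Its total mass $A$ is at most $\pi\sum|c_i|$. Let $\tilde m$ be the $\Gamma$-invariant lift of $m$ to $\H^4$.

Fix a closed 4-form $\Theta$ on $\H^4\times\H^4$ which represents the Thom class of the diagonal, is supported in $\{d(p,q)<\delta\}$, and is invariant under the diagonal action of the orientation preserving isometries. Such a form is obtained by transporting, via the exponential map, a Thom form of $T\H^4$ with small support built from the Levi-Civita connection \cite{MQ}. By invariance, $\Theta$ is bounded. The sum of its $\Gamma$-translates in one variable descends to a form on $M\times M$ dual to the diagonal. Integrating this form over $z$ in the first variable, we obtain a closed compactly supported 2-form $\alpha$ on $M$ which is Poincar\'e dual to $a$. For a lift $\tilde p$ of $p\in M$,
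\begin{equation}\label{point}
|\alpha(p)|\le C\,\tilde m\big(B(\tilde p,\delta)\big).
\end{equation}

For any Radon measure $\nu$ on $M$ with lift $\tilde\nu$, Fubini's theorem gives
$$
\int_M\tilde m\big(B(\tilde p,\delta)\big)\,d\nu(p)=\int_M\tilde\nu\big(B(\tilde q,\delta)\big)\,dm(q),
$$
since both sides are the integral of $\#\{\gamma\in\Gamma:d(\tilde p,\gamma\tilde q)<\delta\}$ against $\nu\times m$. We apply this to the volume of $M$ and to the 3-dimensional volume of $\partial M_0$. Together with (\ref{point}) and Lemma \ref{cones}, this yields
\begin{equation}\label{three}
\int_M|\alpha|\le CA,\qquad\int_{\partial M_0}|\alpha|\le CA,\qquad\sup_{M_0}|\alpha|\le CA.
\end{equation}
In the same way a cycle representing $b$, of total weighted area $A'$, gives a form $\beta$ satisfying (\ref{three}) with $A'$ in place of $A$. We have $\langle a,b\rangle=\int_M\alpha\wedge\beta$.

\medskip
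3.4. Step 3. By (\ref{three}),
$$
\Big|\int_{M_0}\alpha\wedge\beta\Big|\le CAA'.
$$
Now consider one of the sets $\T=\T_H$. On $\T$ we can write $\alpha=d\phi$ and $\beta=d\psi$, where $\phi,\psi$ are smooth and have compact supports (which may meet $\partial\T$). Indeed, in the parabolic case $\T\cong Y\times[0,\infty)$, and we integrate along the vertical rays from infinity. In the loxodromic case $\K_H$ is contractible and lies within a bounded distance of the axis. So $\T$ is compact and homotopy equivalent to a circle, and $H^2(\T,\R)=0$.

By Stokes' theorem, Lemma \ref{cones}(iii), Proposition \ref{link} and (\ref{three}) for $\beta$,
$$
\Big|\int_\T\alpha\wedge\beta\Big|=\Big|\int_{\partial\T}\phi\wedge d\psi\Big|\le CA'\int_{\partial\T}|\alpha|.
$$
Summing over all $\T$ and using (\ref{three}) for $\alpha$, we obtain $|\langle a,b\rangle|\le CAA'$. Taking the infimum over the two cycles proves Theorem \ref{t1}. \qed

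\section{Proof of Theorem \ref{t2}}

4.1. {\bf Notations.} In this section $b_i$ denotes Betti numbers over $\F$. Surfaces other than $\Sigma$ may be disconnected and nonorientable. A closed locally flat surface $S$ in an oriented 4-manifold has a normal bundle \cite[\S9.3]{FQ}, and $e(S)\in\Z$ denotes its (twisted) normal Euler number. We use three known results.

\smallskip
{\bf (T)} A complete Riemannian 4-manifold with $|K|\le K_0$ and injectivity radius at least $i_0$ has a smooth triangulation whose metric with regular unit simplices is bilipschitz to the Riemannian one. The bilipschitz constant, and hence the number of simplices at a vertex, is bounded in terms of $K_0$ and $i_0$. See \cite{Bo2} for this formulation, and also \cite{At,BDG}. (For hyperbolic $M$ one can use \cite{Br} instead in Step 1 below.)

\smallskip
{\bf (D)} In a 4-manifold made of regular unit simplices, an integral Lipschitz 2-cycle of area $A$ is homologous to an integral simplicial cycle whose coefficients have absolute values summing to at most $CA$. This is the Federer--Fleming deformation theorem; see \cite[Theorem 10.3.3]{E}. The deformation is performed in each simplex separately, so $C$ is universal.

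\smallskip
{\bf (G)} If $\hat P\to P$ is a double covering of a closed oriented 4-manifold, branched along a closed locally flat surface $S$, then
$$
\sign\hat P=2\sign P-e(S)/2.
$$
This is the $G$-signature theorem for involutions; see \cite{Ma}, and \cite[Theorem 14B.2]{W} for the topological case.

\medskip
4.2. We first replace a cycle of small area by an embedded surface of small complexity.

\begin{lem}\label{small}
Let $M$ be a complete oriented 4-manifold with $|K_M|\le1$ whose intersection pairing on $H_2(M,\F)$ is zero. Let $z$ be an integral Lipschitz 2-cycle of area $A$. Suppose that the injectivity radius is at least $1$ on the 2-neighborhood of the support of $z$. Then $z$ is homologous modulo 2 to a closed locally flat surface $S$ with $e(S)=0$ and $b_1(S)+b_2(S)\le CA$.
\end{lem}

\proof Step 1. Let $\{p_i\}$ be a maximal $1/10$-separated subset of the support of $z$. Fix a smooth function $\eta$ with values in $[0,1]$, equal to $1$ on $[0,1/5]$ and to $0$ on $[1/2,\infty)$. Put
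$$
w=1-\prod_i\big(1-\eta(d(\cdot,p_i))\big),\qquad U=\{w>0\}.
$$
Then $w=1$ near $z$. Volume and Hessian comparison give $|\nabla w|+|\nabla^2w|\le C$. Multiply the metric of $U$ by $w^{-2}$. The new metric is complete, since $w$ is Lipschitz and vanishes on $\partial U$. Its curvature on the plane spanned by vectors $v_1,v_2$, orthonormal in the old metric, is
$$
w^2K_M+w\big(\nabla^2w(v_1,v_1)+\nabla^2w(v_2,v_2)\big)-|\nabla w|^2,
$$
which is universally bounded. On the old ball of radius $cw(p)$ about $p\in U$, the function $w$ is within a factor $2$ of $w(p)$. Hence the new unit balls have volume at least $c$, and by \cite{CGT} the new injectivity radius is at least $c$.

Triangulate $U$ using (T). The area of $z$ has not changed. By (D), $z$ is homologous to a simplicial cycle $z'$ supported on at most $CA$ triangles.

Step 2. Let $N$ be the second derived neighborhood of the support of $z'$. It is a compact PL 4-manifold, and $\partial N$ is triangulated with at most $CA$ tetrahedra. By hypothesis, $[z']\in H_2(N,\F)$ pairs trivially with all of $H_2(N,\F)$. By Lefschetz duality its image in $H_2(N,\partial N;\F)$ is zero. So it is the image of a class in $H_2(\partial N,\F)$.

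Represent the Poincar\'e dual of this class by a simplicial 1-cocycle on $\partial N$. On each tetrahedron the cocycle is the coboundary of a coloring of the vertices in two colors. If both colors occur, take the triangle or quadrilateral with vertices at midpoints of edges which separates them. These polygons form a closed surface $S\subset\partial N$ in the required class. It has at most $CA$ cells, which bounds its Betti numbers. The collar of $\partial N$ provides a nowhere vanishing normal field, so $e(S)=0$. \qed

\medskip
4.3. Our manifolds need not be interiors of compact ones, so signatures require some care. If the intersection pairing on $H_2(W,\R)$ has finite rank, let $\sign W$ be the signature of its quotient by the radical.

\begin{lem}\label{sig}
Let $W$ be an oriented 4-manifold with $b_2(W)<\infty$.

(i) The real intersection pairing has rank at most $b_2(W)$.

(ii) If a closed bicollared 3-manifold $Z$ divides $W$ into $W_1$ and $W_2$, then $\sign W=\sign W_1+\sign W_2$.
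\end{lem}

\proof (i) Suppose that the rank is at least $j$. Then pairing with $j$ suitable integral classes maps $H_2(W,\Z)$ onto a subgroup of rank $j$ in $\Z^j$, which is free. Hence $H_2(W,\Z)\otimes\F$ has dimension at least $j$, and this space embeds in $H_2(W,\F)$.

(ii) This is Novikov's argument. The image $I$ of $H_2(Z,\R)$ in $H_2(W,\R)$ is isotropic. By Poincar\'e duality in $Z$, the subspace $I^\perp$ is the kernel of the Mayer--Vietoris map to $H_1(Z,\R)$. So $I^\perp$ is the image of the orthogonal sum $H_2(W_1,\R)\oplus H_2(W_2,\R)$. Restricting a form of finite rank to the orthogonal complement of an isotropic subspace does not change its signature. \qed

\begin{lem}\label{branch}
Let $M$ be a smooth oriented 4-manifold without boundary, and let $\Sigma\subset M$ be a closed oriented connected locally flat surface whose inclusion is a homotopy equivalence. Suppose that $e(\Sigma)$ is even. If $S\subset M$ is a closed locally flat surface homologous to $\Sigma$ modulo 2, and $e(S)=0$, then
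$$
|e(\Sigma)|\le2+4b_1(S)+2b_2(S).
$$
\end{lem}

\proof All chains and homology groups in this proof have coefficients in $\F$. The class $[\Sigma]$ generates $H_2(M)$ and has square zero. Hence it vanishes in the locally finite homology group
$$
H_2^{lf}(M)\cong H^2(M)=\operatorname{Hom}(H_2(M),\F).
$$
So $\Sigma=\partial D$ for a locally finite 3-chain $D$, and $S=\partial(D+D')$ for a finite chain $D'$. Intersection with $D$ and with $D+D'$ defines classes in $H^1(M\setminus\Sigma)$ and $H^1(M\setminus S)$ which are nonzero on all meridians. Let $M_\Sigma$ and $M_S$ be the corresponding double branched coverings of $M$.

Let $F$ be $\Sigma$ or $S$. Apply the transfer exact sequence of a double covering to the exterior of $F$, relative to its boundary. By excision it gives $\dim H_2(M_F,F)\le2\dim H_2(M,F)$. Therefore
$$
b_2(M_F)\le b_2(F)+2\dim H_2(M,F).
$$
We have $H_2(M,\Sigma)=0$. Since $H_2(S)\to H_2(M)$ is onto, $H_2(M,S)$ embeds in $H_1(S)$. By Lemma \ref{sig}(i),
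\begin{equation}\label{sb}
|\sign M_\Sigma|\le1,\qquad|\sign M_S|\le b_2(S)+2b_1(S).
\end{equation}

Choose a compact smooth 4-dimensional submanifold $X\subset M$ containing $\Sigma$, $S$ and $D'$ in its interior. Let $X_\Sigma\subset M_\Sigma$ and $X_S\subset M_S$ be its preimages. The two coverings are isomorphic over $M\setminus\operatorname{int}X$. So we can form the closed manifold $\hat P=X_S\cup(-X_\Sigma)$, and Lemma \ref{sig}(ii) gives
$$
\sign\hat P=\sign X_S-\sign X_\Sigma=\sign M_S-\sign M_\Sigma.
$$
On the other hand, $\hat P$ is a double branched covering of the double $P=X\cup(-X)$, whose signature is zero. The branch locus consists of $S$ in the first copy of $X$ and $\Sigma$ in the second. Its normal Euler number is $-e(\Sigma)$. By (G), $\sign\hat P=e(\Sigma)/2$. Now use (\ref{sb}). \qed

\medskip
4.4. We can now prove Theorem \ref{t2}. Put $e=\langle[\Sigma],[\Sigma]\rangle=e(\Sigma)$. Replace $M$ by the covering corresponding to $\pi_1(\Sigma)$. The surface lifts with the same normal bundle. Its inclusion becomes a homotopy equivalence, since both spaces are aspherical.

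Straighten a fundamental cycle of $\Sigma$ consisting of $4g-2$ triangles. In curvature at most $-1$ a straight triangle has area at most $\pi$ (see \cite{Gr,IY}). Multiply all lengths by $\kappa$. Now $-1\le K_M<0$, and $[\Sigma]$ is represented by an integral Lipschitz cycle $z$ of area at most $\pi\kappa^2(4g-2)$.

The closed 2-neighborhood of the support of $z$ is compact. So only finitely many nontrivial conjugacy classes of $\pi_1(M)$ are represented by loops of length at most $2$ meeting it. The surface group $\pi_1(M)$ is residually finite and has a subgroup of index $2$. Hence it has a normal subgroup of finite {\em even} index $d$ which avoids all these classes. Let $M'\to M$ be the corresponding covering, and let $\Sigma'$ and $z'$ be the full preimages of $\Sigma$ and $z$.

The inclusion $\Sigma'\subset M'$ is a homotopy equivalence, and $e(\Sigma')=de$ is even. Thus the intersection pairing on $H_2(M',\F)$ is zero. The cycle $z'$ is homologous to $\Sigma'$ and has area at most $d\pi\kappa^2(4g-2)$. The injectivity radius of $M'$ is at least $1$ on the 2-neighborhood of its support. Lemmas \ref{small} and \ref{branch} give
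$$
d\,|e|\le2+Cd\,\kappa^2(4g-2).
$$
Dividing by $d$, and using $g\ge2$ and $\kappa\ge1$, we obtain Theorem \ref{t2}. \qed

\medskip
Corollary \ref{c1} is the case of the zero section with $\kappa=1$. The lower bound in Corollary \ref{c2} follows from Theorem \ref{t2} and $\kappa\ge1$.

\section{Proof of Theorem \ref{t3}}

The surfaces $Q_1,Q_2$ will cross inside a cusp of rank 2. Variable curvature allows the shape of the cusp torus to change slowly from place to place, so that curves of very different slopes are short in different places.

\medskip
5.1. Step 1. Write the points of $\H^4$ as $(x_1,x_2,s,t)$, $t>0$. Let $F$ be a Fuchsian group acting on the plane $\{x_2=s=0\}$, whose quotient is a once-punctured torus of finite area. Normalize it so that the stabilizer of $\infty$ is generated by $\gamma:x_1\mapsto x_1+1$, and extend the action to $\H^4$ in the standard way. The nearest point projection to the plane is $F$-equivariant and sends $(x_1,x_2,s,t)$ to a point of height $(x_2^2+s^2+t^2)^{1/2}$. So, by Shimizu's lemma, the region
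$$
\{x_2^2+s^2+t^2>1\}/\langle\gamma\rangle
$$
embeds in $\H^4/F$. Remove from $\H^4/F$ the part $\{|x_2|>2\}$ of this region, and glue the totally geodesic boundary components $\{x_2=\pm2\}$ by the translation in $x_2$. After rescaling $x_2$, the resulting oriented hyperbolic manifold contains $T^2\times\{s^2+t^2>1\}$, where $T^2=\R^2/\Z^2$, with the metric
\begin{equation}\label{std}
t^{-2}\big(dx_1^2+16\,dx_2^2+ds^2+dt^2\big).
\end{equation}
Remove $T^2\times\{s^2+t^2>4\}$ and call the result $W$. It is metrically complete, its boundary is $T^2\times\{s^2+t^2=4\}$, and by van Kampen's theorem
$$
\pi_1(W)=F*_{\langle\gamma\rangle}\Z^2,\qquad\Z^2=\pi_1(\partial W).
$$
The punctured torus, truncated at height $2$, is a compact surface $P\subset W$. Its boundary is a circle of class $(1,0)$ in the torus over $(s,t)=(0,2)$.

\medskip
5.2. Step 2. Let $\H^2=\{(s,t):t>0\}$. For large $R$ consider the half-planes
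$$
D_j=\{(s-jR)^2+t^2\le4\},\qquad j=1,2,3,4.
$$
Their mutual hyperbolic distances tend to infinity with $R$. Choose a smooth function $\tau:\H^2\to[0,1]$ equal to $0$ on the 1-neighborhood of $D_1\cup D_3$ and to $1$ on the 1-neighborhood of $D_2\cup D_4$. Using slowly varying functions of the distances to $D_2$ and $D_4$, we arrange that the hyperbolic gradient and Hessian of $\tau$ tend to zero uniformly as $R\to\infty$. Give $T^2\times\H^2$ the complete metric
\begin{equation}\label{var}
t^{-2}\big(dx_1^2+16\,(dx_2-n\tau\,dx_1)^2+ds^2+dt^2\big).
\end{equation}

Near a point lying over $(s_0,t_0)$, replace the coordinate $x_2$ by $x_2-n\tau(s_0,t_0)x_1$. Then translate and dilate all coordinates so that $(s_0,t_0)$ becomes $(0,1)$. In these coordinates the 2-jet of (\ref{var}) at our point tends to that of (\ref{std}) as $R\to\infty$, uniformly in the point. Thus the sectional curvature of (\ref{var}) tends to $-1$ uniformly.

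Over the 1-neighborhoods of $D_1$ and $D_3$ the metric (\ref{var}) equals (\ref{std}). Over those of $D_2$ and $D_4$ it is the image of (\ref{std}) under the automorphism $(x_1,x_2)\mapsto(x_1,x_2+nx_1)$ of $T^2$. Replace each $T^2\times D_j$ by a copy $W_j$ of $W$. We glue by the translation in $s$, composed with this automorphism when $j=2,4$. The result is a smooth complete oriented Riemannian manifold $M$. For large $R$, after a constant rescaling, $-\kappa^2\le K_M\le-1$.

\medskip
5.3. Step 3. Let $P_j\subset W_j$ be the copy of $P$, and let $p_j=(jR,2)\in\partial D_j$. The geodesic segments $[p_1,p_3]$ and $[p_2,p_4]$ lie in $\{t>2\}$ except for their endpoints, and they cross once, transversally. Join $P_1$ to $P_3$ by the product of a straight circle of class $(1,0)$ with $[p_1,p_3]$. Join $P_2$ to $P_4$ by the product of a straight circle of class $(1,n)$ with $[p_2,p_4]$. After smoothing corners we get embedded closed orientable surfaces $Q_1,Q_2$ of genus $2$.

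These surfaces meet only in the torus over the crossing point of the segments. There the two circles have $n$ transversal intersections of the same sign. Hence $|\langle[Q_1],[Q_2]\rangle|=n$.

Finally, $\pi_1(M)$ is the amalgam of the four groups $\pi_1(W_j)$ over $\Z^2$, and $F\cap\Z^2=\langle\gamma\rangle$ in $\pi_1(W)$. So reduced words in $\pi_1(Q_i)=F*_{\langle\gamma\rangle}F$ remain reduced in $\pi_1(M)$, and both surfaces are incompressible. \qed

\section{Appendix}

We prove the upper bound in Corollary \ref{c2}. As in \cite{An}, the metric is a warped connection metric.

\begin{lem}
Let $k=(g-1)/(2(|e|+g-1))$. Then $M(e,g)$ has a complete metric with $-2\le K\le-k$.
\end{lem}

\proof Give the base a metric $ds^2$ of curvature $-k$, with area form $\omega$. Its area is $4\pi(g-1)/k$. So the unit circle bundle has a connection form $\vartheta$, with fibers of length $2\pi$, such that
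$$
d\vartheta=2\eta\,\omega,\qquad|\eta|=\frac{|e|\,k}{4(g-1)}\le\frac18.
$$
The formula
$$
d\rho^2+\cosh^2\!\rho\;ds^2+\sinh^2\!\rho\;\vartheta^2
$$
defines a smooth complete metric on $M(e,g)$. Take an orthonormal frame with $v_0=\partial_\rho$, with $v_1,v_2$ horizontal and positively oriented, and with $v_3$ tangent to the circles. Put $q=\eta\sinh\rho/\cosh^2\rho$. The structure equations show that the plane with unit bivector $\sum_{i<j}\xi_{ij}\,v_i\wedge v_j$ has curvature $K$ given by
\begin{align*}
-K={}&\xi_{01}^2+\xi_{02}^2+\xi_{03}^2+(1-q^2)(\xi_{13}^2+\xi_{23}^2)\\
&+\Big(\frac{k+\sinh^2\rho}{\cosh^2\rho}+3q^2\Big)\xi_{12}^2+\frac{6\eta}{\cosh^3\rho}\,\xi_{03}\xi_{12}.
\end{align*}
By the Pl\"ucker relation $\xi_{03}\xi_{12}=\xi_{02}\xi_{13}-\xi_{01}\xi_{23}$, the last term has absolute value at most
$$
\tfrac38\big(\xi_{01}^2+\xi_{02}^2+\xi_{13}^2+\xi_{23}^2\big).
$$
Since $|q|\le1/16$ and $k\le1/2$, we conclude that $k\le-K\le2$. \qed

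\medskip
After rescaling, this metric has $-2/k\le K\le-1$, and $2/k=4\big(1+|e|/(g-1)\big)$.

\begin{thebibliography}{99}

\bibitem{AC} S. Anan'in, P. V. Chiovetto, {\em A couple of real hyperbolic disc bundles over surfaces}, arXiv:1609.02206.

\bibitem{An} M. Anderson, {\em Metrics of negative curvature on vector bundles}, Proc. Amer. Math. Soc. 99 (1987), 357--363.

\bibitem{AK} V. Arnold, B. Khesin, ``Topological Methods in Hydrodynamics'', Springer, 1998.

\bibitem{At} O. Attie, {\em Quasi-isometry classification of some manifolds of bounded geometry}, Math. Z. 216 (1994), 501--527.

\bibitem{Be1} I. Belegradek, {\em Intersections in hyperbolic manifolds}, Geom. Topol. 2 (1998), 117--144.

\bibitem{Be2} I. Belegradek, {\em Pinching, Pontrjagin classes, and negatively curved vector bundles}, Invent. Math. 144 (2001), 353--379.

\bibitem{BDG} J.-D. Boissonnat, R. Dyer, A. Ghosh, {\em Delaunay triangulation of manifolds}, Found. Comput. Math. 18 (2018), 399--431.

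\bibitem{Bo1} B. H. Bowditch, {\em Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993), 245--317.

\bibitem{Bo2} B. H. Bowditch, {\em Bilipschitz triangulations of riemannian manifolds}, preprint, University of Warwick.

\bibitem{Br} W. Breslin, {\em Thick triangulations of hyperbolic $n$-manifolds}, Pacific J. Math. 241 (2009), 215--225.

\bibitem{Ch} J. C. Cha, {\em A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. 69 (2016), 1154--1209.

\bibitem{CG} J. Cheeger, M. Gromov, {\em Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Diff. Geom. 21 (1985), 1--34.

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, {\em Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Diff. Geom. 17 (1982), 15--53.

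\bibitem{DJLT} A. Davies, A. Juh\'asz, M. Lackenby, N. Toma\v{s}ev, {\em The signature and cusp geometry of hyperbolic knots}, Geom. Topol. 28 (2024), 2313--2343.

\bibitem{E} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson, W. Thurston, ``Word Processing in Groups'', Jones and Bartlett, 1992.

\bibitem{FQ} M. Freedman, F. Quinn, ``Topology of 4-Manifolds'', Princeton University Press, 1990.

\bibitem{Gr} M. Gromov, {\em Volume and bounded cohomology}, Publ. Math. IHES 56 (1982), 5--99.

\bibitem{GLT} M. Gromov, H. B. Lawson, W. Thurston, {\em Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IHES 68 (1988), 27--45.

\bibitem{Ho} S. L. Ho, {\em On conformally flat circle bundles over surfaces}, arXiv:1412.5824.

\bibitem{HS} W.-C. Hsiang, R. Szczarba, {\em On embedding surfaces in four-manifolds}, Proc. Symp. Pure Math. 22, AMS, 1971, 97--103.

\bibitem{IY} H. Inoue, K. Yano, {\em The Gromov invariant of negatively curved manifolds}, Topology 21 (1982), 83--89.

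\bibitem{Ka1} M. Kapovich, {\em Flat conformal structures on 3-manifolds. The existence problem, I}, Siberian Math. J. 30 (1989), no. 5.

\bibitem{Ka} M. Kapovich, {\em Intersection pairing on hyperbolic 4-manifolds}, MSRI preprint, 1992; arXiv:2510.16848.

\bibitem{Ku} N. Kuiper, {\em Hyperbolic 4-manifolds and tesselations}, Publ. Math. IHES 68 (1988), 47--76.

\bibitem{LRS} A. Levine, D. Ruberman, S. Strle, {\em Nonorientable surfaces in homology cobordisms}, Geom. Topol. 19 (2015), 439--494.

\bibitem{Ma} W. S. Massey, {\em Proof of a conjecture of Whitney}, Pacific J. Math. 31 (1969), 143--156.

\bibitem{MQ} V. Mathai, D. Quillen, {\em Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986), 85--110.

\bibitem{Re} A. Reznikov, {\em Yamabe spectra}, Duke Math. J. 89 (1997), 87--94.

\bibitem{Ro} V. A. Rokhlin, {\em Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. 5 (1971), 39--48.

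\bibitem{W} C. T. C. Wall, ``Surgery on Compact Manifolds'', 2nd edition, AMS, 1999.

\end{thebibliography}
\end{document}
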